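\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\UU}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\ee}{\mathsf e}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Generic H\"older Cusps in Gas Dynamics for Large Data}
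\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the first singularity of the 1D nonisentropic Euler equations for generic data of H\"older regularity, with no smallness assumption. For $0<r\le 1$, an open and dense subset of the $C^{1,r}$ data that blow up forms a single cusp of exponent $\frac1{1+r}$. On the line, for data tending to a constant state, this subset is open and dense among all data. For every $r>0$, the cusp of exponent $\frac1{1+r}$ is stable with codimension $\lceil r\rceil-1$ near any solution that forms it. This proves a conjecture of Neal, Rickard, Shkoller and Vicol. The main step is that the transfer matrix along the collapsing characteristics is smoother than the gradient of the data.
\end{abstract}

\maketitle

\section{Introduction}

When a sound wave in a gas breaks, it first steepens to a cusp, called the \emph{pre-shock}. For smooth data the typical cusp is a cube root. Neal, Rickard, Shkoller and Vicol \cite{NRSV} discovered that data of limited regularity can produce any exponent $\nu\in[\frac12,1)$ in a stable way. Their solutions are small perturbations of a particular simple wave. We show that in the appropriate H\"older space these cusps are the generic singularity for data of any size. We also determine the stability of every exponent $\nu\in(0,1)$.

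\subsection{The Euler equations}

An ideal gas with adiabatic exponent $\gamma>1$ obeys
\begin{equation}\label{eq:cons}
\p_t\rho+\p_y(\rho u)=0,\qquad \p_t(\rho u)+\p_y(\rho u^2+p)=0,\qquad \p_tE+\p_y((E+p)u)=0,
\end{equation}
where $E=\frac12\rho u^2+\frac p{\gamma-1}$. Define the entropy $k$ by $p=\frac1\gamma\rho^\gamma e^k$, and put $\alpha=\frac{\gamma-1}2$ and $\sigma=\frac1\alpha e^{k/2}\rho^\alpha$. The sound speed is $\alpha\sigma$. With $D_t=\p_t+u\p_y$, classical solutions satisfy
\begin{equation}\label{eq:euler}
D_tu+\alpha\sigma\p_y\sigma=\tfrac\alpha{2\gamma}\sigma^2\p_yk,\qquad D_t\sigma+\alpha\sigma\p_yu=0,\qquad D_tk=0 .
\end{equation}

\begin{theorem}[\bf Main result, abbreviated]\label{thm:short}
Let $\gamma>1$, $\nu\in(0,1)$ and $r=\frac1\nu-1$. Consider nonvacuous data with $1+r$ derivatives in the H\"older sense, of arbitrary size, which are either periodic or tend to a constant state on the line.
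\begin{enumerate}
\item If $\nu\ge\frac12$, the data whose first singularity is a single $C^\nu$ cusp are open and dense in the set of data that blow up. On the line they are open and dense in the set of all data.
\item For every $\nu$, near any datum that forms a $C^\nu$ cusp, the data that form one on the characteristic with the same starting point make up a Lipschitz manifold of codimension $\lceil r\rceil-1$.
\item The $C^\nu$ cusp forms from a nonempty open set of such data if and only if $\nu\ge\frac12$ or $\nu=\frac13$.
\end{enumerate}
\end{theorem}

The full statements are Theorems~\ref{thm:generic} and~\ref{thm:codim}.

\subsection{Prior results}

Finite-time breakdown for hyperbolic systems goes back to Lax \cite{Lax} and John \cite{John}. The $C^{1/3}$ pre-shock was constructed in \cite{Leb,Kong,BSV,BDSV}, among other works, and for general systems near simple waves in \cite{ACG}. For the Burgers equation, self-similar cusps of all exponents are classified in \cite{CGM}. For the Euler equations, three results are closest to ours.

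In \cite{NRSV}, whose parameter $\beta$ is our $1/r$, the range $\nu\ge\frac12$ is treated near a simple wave. The subdominant Riemann variable and the entropy are assumed to be close to constants in $W^{2,1/(1-r)}$, a proper subspace of $C^{1,r}$ when $r<1$. Finite-codimension stability for $\nu<\frac12$ is proved there for Burgers and conjectured for Euler \cite[\S2.3]{NRSV}.

Neal, Shkoller and Vicol \cite{NSV} treated the exponents $\nu=\frac1{2m+1}$, after the case $m=2$ in \cite{BI}. They obtained codimension $2m-2$ in $W^{2m+2,\infty}$, again near a simple wave. We obtain all real exponents near arbitrary solutions. For their exponents we recover the codimension $2m-2$ in $W^{2m+1,\infty}$.

Chen, Hu and Shen \cite{CHS} allow large data. They show for the \emph{isentropic} equations that generic compressive $C^3$ data form finitely many $C^{1/3}$ cusps. Their proof uses Thom's transversality theorem, following \cite{BC}. We allow variable entropy, and data that are too rough for that method.

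\subsection{New ideas}

We use the labels of both acoustic families as coordinates, which makes the equations semilinear. This device is classical \cite{CF}, and it is also the basis of \cite{BC,CHS}. Our unknowns are weighted versions of the differentiated Riemann variables of \cite{BDSV,NRSV}, written in the thermodynamic variables of \cite{CYZ}. The lower bound on the density follows the invariant region method of Chen \cite{Chen}. We add the following.
\begin{itemize}
\item[1.] The energy flux through characteristics bounds the amplitude. This replaces the bound of \cite{CYZ}, which assumes that the entropy has finite total variation on the line.
\item[2.] At the blowup time, the Jacobian of the fast characteristic flow has the form $FJ_0+GP_0$. Here $(J_0,P_0)$ is an explicit function of the data and their gradient. Although $P_0$ has only $r$ derivatives, $F$ and $G$ have strictly more. At small scales, the large-data problem therefore behaves like the Burgers equation.
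\item[3.] One explicit concentrated perturbation separates the blowup times of the two acoustic families. A second one creates the cusp.
\end{itemize}

\subsection{Riemann variables}

Put $w=u+\sigma$, $z=u-\sigma$ and $U=(w,z,k)$. The 3-characteristics have speed $u+\alpha\sigma$ and the 1-characteristics have speed $u-\alpha\sigma$. We write $\p_\pm=\p_t+(u\pm\alpha\sigma)\p_y$, and $\eta(a,t)$ for the 3-characteristic with $\eta(a,0)=a$. The differentiated Riemann variables are
\[
q^w=\p_yw-\tfrac1{2\gamma}\sigma\p_yk,\qquad q^z=\p_yz+\tfrac1{2\gamma}\sigma\p_yk .
\]
The reflection $(y,u)\mapsto(-y,-u)$ exchanges the two acoustic families.

\section{Motivation: Burgers' equation}\label{sec:burgers}

If $z_0$ and $k_0$ are constant, the solution is a simple wave. Then $w\circ\eta=w_0$ and
\begin{equation}\label{eq:simple}
\eta_a(a,t)=1+\tfrac{1+\alpha}2\,t\,w_0'(a).
\end{equation}
Suppose $w_0'$ has a negative minimum, attained only at $a_*$, and $w_0'(a)-w_0'(a_*)$ is comparable to $|a-a_*|^r$ near $a_*$. At the blowup time $T_*$, the distance $|\eta(a,T_*)-\eta(a_*,T_*)|$ is comparable to $|a-a_*|^{1+r}$. Hence $w(\cdot,T_*)$ has a cusp of exponent $\frac1{1+r}$.

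Let $r\le1$. A $C^{0,r}$ function exceeds its minimum by at most $C|a-a_*|^r$, where $a_*$ is a minimum point. Adding $\eps|a-a_*|^r$ makes this order exact, and the exact order survives all perturbations of seminorm less than $\eps$. So the cusp is generic for Burgers. If $r>1$, a perturbation preserves the order $r$ at $a_*$ only when $\lceil r\rceil-1$ Taylor coefficients vanish. Our aim is to carry these two observations over to arbitrary solutions of \eqref{eq:euler}.

\section{The result}

\subsection{Local well-posedness}\label{sec:lwp}

We use the classical $C^1$ theory \cite{HW,LY}. Let $U_0\in C^1(\RR)$ have bounded derivative and take values in a compact set $K\subset\{\sigma>0\}$. Then there is a unique $C^1$ solution with bounded derivative and values in a compact subset of $\{\sigma>0\}$, on a time interval that depends only on $K$ and $\|U_0'\|_{L^\infty}$. We denote the maximal time of existence by $T_*\in(0,\infty]$.

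\subsection{Assumptions on the initial data}

For $s=m+\mu$ with $m\in\{0,1,\dots\}$ and $\mu\in(0,1]$, let $\CC^s=C^{m,\mu}$, with norm $\|\cdot\|_s$. Thus $\CC^j=W^{j,\infty}$ for integers $j\geq1$. The supremum norm is $\|\cdot\|_0$.

The spatial domain $\Omega$ is $\TT$ or $\RR$, and we lift functions on $\TT$ to $\RR$. For $r>0$, let $X^r$ be the set of $U_0\in\CC^{1+r}(\Omega)^3$ with $\sigma_0>0$. If $\Omega=\RR$, we fix a constant state $U_\infty$ with $\sigma_\infty>0$, and we require $U_0-U_\infty$ to be a $\CC^{1+r}$ limit of compactly supported functions. Let
\[
\BB^r=\{U_0\in X^r:\ T_*<\infty\}.
\]

\subsection{Notation}

Throughout,
\[
n=\lceil r\rceil-1,\qquad r_1=\min\{r,1\},\qquad r_2=\min\{r,2\}.
\]
We write $A\les B$ or $A=\OO(B)$ for a bound with a constant, and $A\sim B$ if $A/B$ lies between two positive constants. When two solutions $U$ and $\tilde U$ are compared, $\delta X=\tilde X-X$ for any quantity $X$. A \emph{Lipschitz manifold of codimension $m$} is the graph of a Lipschitz map from an open subset of a closed subspace of codimension $m$ into a complementary subspace. We use the standard interpolation inequality $\|v\|_s\les\|v\|_0^{1-s/s'}\|v\|_{s'}^{s/s'}$ for $0<s<s'$ \cite[Appendix A]{Hor}.

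\subsection{Statement of the theorems}

\begin{definition}\label{def:cusp}
Let $\nu\in(0,1)$. A datum \emph{forms a $C^\nu$ cusp in $w$} if $T_*<\infty$ and there is $y_*\in\Omega$ such that:
\begin{itemize}
\item[(a)] $U$ extends continuously to $\Omega\times[0,T_*]$, and $\p_yU$ extends continuously to the complement of the point $(y_*,T_*)$ in this set;
\item[(b)] $\p_yz$ and $\p_yk$ are bounded;
\item[(c)] $-\p_yw(y,T_*)\sim|y-y_*|^{\nu-1}$ near $y_*$.
\end{itemize}
Cusps in $z$ are defined by reflection. A datum \emph{forms a $C^\nu$ cusp} if it forms one in $w$ or in $z$.
\end{definition}

By (c), $w(y,T_*)-w(y_*,T_*)\sim-\operatorname{sgn}(y-y_*)|y-y_*|^\nu$. We will see that exactly one $a_*\in\Omega$ satisfies $\eta(a_*,T_*)=y_*$. We call it the \emph{label} of the cusp.

\begin{theorem}[\bf The generic cusp]\label{thm:generic}
Let $\gamma>1$ and $r>0$. The set $\BB^r$ is open in $X^r$, and it is dense if $\Omega=\RR$. The set of data in $X^r$ that form a $C^{1/(1+r_2)}$ cusp is dense in $\BB^r$. It is open if $r\le1$ or $r>2$, and it has empty interior if $1<r<2$.
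\end{theorem}

\begin{theorem}[\bf Stability for all exponents]\label{thm:codim}
Let $\gamma>1$, $r>0$ and $\nu=\frac1{1+r}$. Let $\bar U_0\in X^r$ be any datum that forms a $C^\nu$ cusp in $w$, at $(\bar y_*,\bar T_*)$ and with label $a_*$. Then there are $\theta,s_0>0$ and a neighborhood $\VV$ of $\bar U_0$ in $X^r$ with the following properties.
\begin{itemize}
\item[(i)] The set $\MM$ of data in $\VV$ that form a $C^\nu$ cusp with label $a_*$ is a Lipschitz manifold of codimension $\lceil r\rceil-1$. In particular $\MM=\VV$ if $r\le1$.
\item[(ii)] Let $U_0\in\MM$ and $\eps=\|U_0-\bar U_0\|_{1+r}$. Then $|T_*-\bar T_*|+|y_*-\bar y_*|\les\eps^\theta$, and for $|s|\le s_0$
\begin{equation}\label{eq:profile}
w(y_*+s,T_*)-w(y_*,T_*)=\bigl(1+\OO(\eps^\theta)\bigr)\bigl(\bar w(\bar y_*+s,\bar T_*)-\bar w(\bar y_*,\bar T_*)\bigr).
\end{equation}
The functions $z(\cdot,t)$ and $k(\cdot,t)$ stay bounded in $\CC^{1+\min\{r,\nu\}}$ for $t\le T_*$.
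\item[(iii)] Suppose $r$ is not an even integer. If $U_0\in\VV$ forms a $C^\nu$ cusp with label $a_1$, then there is no $r'>r$ for which $q_0^w$ is of class $\CC^{r'}$ near $a_1$. Hence, among data in $\VV$ that are locally smoother than $\CC^{1+r}$ away from $a_*$, only those in $\MM$ form a $C^\nu$ cusp.
\item[(iv)] Suppose $r$ is an even integer and $\bar q_0^w$ has $r$ continuous derivatives near $a_*$. Then the set of all data in $\VV$ that form a $C^\nu$ cusp, with any label, is a Lipschitz manifold of codimension $r-2$.
\end{itemize}
\end{theorem}

Section~\ref{sec:burgers} supplies data $\bar U_0$ for every $r$. Large examples are also easy to find. Given any datum, make it constant near a point $y_0$ by a uniformly small change. Then add $\ell^{1/2}\psi(\frac{y-y_0}\ell)$ to $w_0$, where $\psi$ is compactly supported and $\psi'$ has a unique minimum, of order $r$. For small $\ell$ this is a simple wave that breaks at a time $\OO(\ell^{1/2})$, before it leaves the constant region.

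Theorem~\ref{thm:short} follows from these two theorems. For its part (3), use Theorem~\ref{thm:codim}(iv) when $r=2$, and the density of $C^{1/3}$ cusps when $r>2$. Theorem~\ref{thm:codim} with $r>1$ proves the conjecture of \cite{NRSV}. In the setting of the main theorem of \cite{NRSV} one may take $\theta=1$; see Remark~\ref{rem:theta}.

We do not know whether $\BB^r$ is dense when $\Omega=\TT$. With variable entropy there are nontrivial periodic solutions that never break \cite{TY}.

\subsection{Outline of the proof}

Section~\ref{sec:id} derives the semilinear system. Section~\ref{sec:init} bounds arbitrary solutions up to $T_*$ and shows that blowup is the vanishing of a Jacobian. Sections~\ref{sec:stab} and~\ref{sec:holder} give difference estimates and H\"older estimates. Section~\ref{sec:3char} proves the gain of regularity and expresses Definition~\ref{def:cusp} in terms of a single function $f$. Section~\ref{sec:proof} proves the theorems by perturbing $f$.

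\section{Key identities}\label{sec:id}

Fix a finite $T_0>0$ and put $T=\min\{T_*,T_0\}$. Define
\[
h=e^{k/2\gamma},\qquad \vp=\sigma/h,\qquad \kappa=1+\tfrac1\alpha,\qquad V=(\vp,h).
\]
Then $q^w=u_y+h\vp_y$ and $q^z=u_y-h\vp_y$, and \eqref{eq:euler} gives
\begin{equation}\label{eq:char}
D_t\vp=-\alpha\vp u_y,\qquad \p_+\vp=-\alpha\vp q^z,\qquad \p_-\vp=-\alpha\vp q^w,\qquad \p_\pm u=\mp h\,\p_\pm\vp .
\end{equation}
Since mass is conserved and $D_th=0$, there is a function $\zeta$, unique up to a constant, with
\[
d\zeta=\alpha^{-\kappa}h\rho\,(dy-u\,dt)=\frac{\vp^\kappa}{\alpha\sigma}(dy-u\,dt).
\]
It satisfies $D_t\zeta=0$ and $\p_\pm\zeta=\pm\vp^\kappa$. Hence $h=H(\zeta)$, where $H=h_0\circ\zeta_0^{-1}\in\CC^{1+r}$. Put $g=H'/H\in\CC^r$. Then
\begin{equation}\label{eq:ky}
\p_yk=2\gamma\,g(\zeta)\,\vp^\kappa/(\alpha\sigma).
\end{equation}

Let $a$ and $b$ be the initial positions of the 3-characteristic and the 1-characteristic through $(y,t)$. The map $(y,t)\mapsto(a,b)$ is a $C^1$ diffeomorphism from $\RR\times[0,T)$ onto a set $D\subset\{a\le b\}$. It sends $\{t=0\}$ to the diagonal. If $(a,b)\in D$, then $D$ contains the \emph{past triangle} $\{(a',b'):a\le a'\le b'\le b\}$. We have $\p_b=t_b\p_+$ and $\p_a=t_a\p_-$, with $t_b>0>t_a$. Therefore
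\begin{equation}\label{eq:first}
t_b=\vp^{-\kappa}\zeta_b,\qquad t_a=-\vp^{-\kappa}\zeta_a,\qquad u_b=-h\vp_b,\qquad u_a=h\vp_a ,
\end{equation}
and $\zeta_a,\zeta_b>0$. Eliminating $t$ and $u$ gives
\begin{equation}\label{eq:wave}
\zeta_{ab}=\frac\kappa{2\vp}(\zeta_a\vp_b+\zeta_b\vp_a),\qquad \vp_{ab}=-\frac{g(\zeta)}2(\zeta_a\vp_b+\zeta_b\vp_a).
\end{equation}
This computation is valid in distributions, because $h$ and $\vp^{-\kappa}$ are $C^1$. The right sides are continuous, so \eqref{eq:wave} holds classically.

Define column vectors $Y^\pm=(J^\pm,P^\pm)$ by
\[
J^+=\vp^{-\kappa/2}\zeta_a,\qquad P^+=h^{1/2}\vp_a,\qquad J^-=\vp^{-\kappa/2}\zeta_b,\qquad P^-=-h^{1/2}\vp_b .
\]
With $A=\frac\kappa2\vp^{-1}h^{-1/2}$ and $B=\frac12g(\zeta)\vp^{\kappa/2}$, the system \eqref{eq:wave} becomes
\begin{equation}\label{eq:Y}
\p_bY^+=N^+Y^+,\qquad -\p_aY^-=N^-Y^-,\qquad N^\pm=\begin{pmatrix}0&AJ^\mp\\ \pm BP^\mp&0\end{pmatrix}.
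\end{equation}
Using time as the parameter along characteristics, this reads
\begin{equation}\label{eq:Yt}
\p_\pm Y^\pm=\NN(V,\p_\pm V)\,Y^\pm,\qquad
\NN(V,\dot V)=\frac1{2h^{1/2}}\begin{pmatrix}0&\kappa\vp^{\kappa/2-1}\\ -\vp^{-\kappa/2}\,\dot h\,\dot\vp&0\end{pmatrix}.
\end{equation}
The matrix function $\NN$ is smooth and does not depend on the data.

From \eqref{eq:char} and $1/t_a=\p_-a=-2\alpha\sigma/\eta_a$ we obtain
\begin{equation}\label{eq:dict}
\eta_a=2\alpha\sigma\vp^{-\kappa/2}J^+,\qquad
q^w=\frac{\vp^{\kappa/2-1}}{\alpha h^{1/2}}\frac{P^+}{J^+},\qquad
q^z=\frac{\vp^{\kappa/2-1}}{\alpha h^{1/2}}\frac{P^-}{J^-}.
\end{equation}
In particular the initial values are
\begin{equation}\label{eq:Y0}
J_0^\pm=J_0:=\frac{\vp_0^{\kappa/2}}{2\alpha\sigma_0}\in\CC^{1+r},\qquad P_0^+=\frac{q_0^w}{2h_0^{1/2}}\in\CC^r,\qquad P_0^-=\frac{q_0^z}{2h_0^{1/2}}\in\CC^r .
\end{equation}

The \emph{transfer matrix} $\UU^\pm$ is the fundamental matrix of the linear equation for $Y^\pm$ in \eqref{eq:Y}, equal to the identity on the diagonal. Its determinant is $1$. Let $(F^\pm,G^\pm)$ be its first row. We often regard quantities with superscript $\pm$ as functions of $(x,t)$, where $x=a$ for $+$ and $x=b$ for $-$. Then
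\begin{equation}\label{eq:JFG}
J^\pm(x,t)=F^\pm(x,t)J_0(x)+G^\pm(x,t)P_0^\pm(x).
\end{equation}

\section{Initial estimates}\label{sec:init}

In \S\S\ref{sec:init}--\ref{sec:holder}, constants depend only on $\gamma$, $r$, $T_0$, and upper bounds for $\|U_0\|_{1+r}$ and $1/\inf\sigma_0$. Note that $h\sim1$, $\zeta_0'\sim1$ and $|g|\les1$.

\begin{lemma}\label{lem:upper}
On $D$ we have $b-a\les t$ and $|u|+\vp\les1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the curve in the $(y,t)$ plane that follows the 3-characteristic from $(a,0)$ to the given point, and then the 1-characteristic down to $(b,0)$. Along $\Gamma$ the function $\zeta$ increases, by a total amount $\zeta_0(b)-\zeta_0(a)\sim b-a$.

The form $E\,dy-(E+p)u\,dt$ is closed by \eqref{eq:cons}. On a characteristic of speed $u\pm\alpha\sigma$ it equals
\[
\Bigl(\frac{u^2}2\mp\frac{u\,\alpha\sigma}\gamma+\frac{(\alpha\sigma)^2}{\gamma(\gamma-1)}\Bigr)\rho\,(dy-u\,dt),
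\]
and the bracket is at least $(\alpha\sigma)^2/(2\gamma^2)$. Hence
\[
\int_\Gamma\vp^2\,d\zeta\les\int_a^bE_0\,dy\les b-a .
\]
By Jensen's inequality, $2t=\int_\Gamma\vp^{-\kappa}d\zeta\gtrsim b-a$.

By \eqref{eq:char}, $\p_+w=\vp\,\p_+h$ and $\p_-z=-\vp\,\p_-h$. The Cauchy--Schwarz inequality now gives
\[
|w-w_0(a)|+|z-z_0(b)|\les\int_\Gamma\vp\,d\zeta\les b-a\les1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lower}
Let $R^+=\vp_a/\zeta_a$ and $R^-=-\vp_b/\zeta_b$. There is $M\les1$ such that $R^\pm<M$ on $D$. Moreover $\vp\sim1$.
\end{lemma}

\begin{proof}
From \eqref{eq:wave},
\[
\p_\pm R^\pm=\tfrac12\vp^\kappa\Bigl(\frac{\kappa R^\pm}\vp\pm g\Bigr)(R^\mp-R^\pm).
\]
Choose $M$ larger than $\|R_0^\pm\|_0$ and $\kappa^{-1}\|g\|_0\sup\vp$. Suppose the bound fails in some past triangle, and take a point of the triangle where it fails at the earliest time. Say $R^+=M$ there. Shortly before this point on its 3-characteristic, the first bracket is positive and bounded, and $R^-<M$. Thus $\p_+(M-R^+)\ge-C(M-R^+)$, and $M-R^+$ cannot reach zero. The case $R^-=M$ is the same.

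Since $R^+=\alpha\vp^{1-\kappa}q^w$ and $R^-=\alpha\vp^{1-\kappa}q^z$, we have $D_t\vp^{1-\kappa}=\frac{\kappa-1}2(R^++R^-)\le(\kappa-1)M$. As $\kappa>1$, this bounds $\vp$ from below.
\end{proof}

\begin{lemma}\label{lem:trans}
On $D$ we have $|\UU^\pm|\les1$ and $|Y^\pm|\sim1$. There is $c_0\gtrsim1$ such that
\begin{equation}\label{eq:trans}
J^\pm\le c_0\quad\Longrightarrow\quad P^\pm\le-c_0,\qquad \p_\pm J^\pm\le-c_0,\qquad G^\pm\ge c_0 .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:lower} gives $|\vp_b|\le2M\zeta_b+\vp_b$ and $|\vp_a|\le2M\zeta_a-\vp_a$. Hence $\int|N^+|\,db\les1$ and $\int|N^-|\,da\les1$ along characteristics. So $\UU^\pm$ and their inverses are bounded, and $|Y^\pm|\sim1$.

Lemma~\ref{lem:lower} also gives $P^\pm\le CJ^\pm$. Since $|Y^\pm|\sim1$, we get $-P^\pm\sim1$ when $J^\pm$ is small. Then $-\p_\pm J^\pm\sim1$ by \eqref{eq:Yt}. Finally, $\det\UU^\pm=1$ implies $J^\pm\UU^\pm_{22}-P^\pm G^\pm=J_0\sim1$, so $G^\pm\sim1$ when $J^\pm$ is small.
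\end{proof}

The first row of $\NN$ is bounded. Hence $J^\pm$, $F^\pm$ and $G^\pm$ are uniformly Lipschitz in $t$ for fixed $x$, and they extend continuously to $t=T$. By \eqref{eq:trans},
\begin{equation}\label{eq:mono}
J^\pm(x,t)\ge\min\{c_0,\ J^\pm(x,t')+c_0(t'-t)\}\qquad\text{for }0\le t\le t'\le T .
\end{equation}

\begin{proposition}[\bf Blowup criterion]\label{prop:crit}
If $T_*<T_0$, then $\inf_xJ^+(x,T_*)=0$ or $\inf_xJ^-(x,T_*)=0$.
\end{proposition}

\begin{proof}
Otherwise $J^\pm$ are bounded below on $D$, by \eqref{eq:mono}. Then $\p_yU$ is bounded, by \eqref{eq:ky} and \eqref{eq:dict}. The values of $U$ stay in a compact subset of $\{\sigma>0\}$. By \S\ref{sec:lwp} the solution continues past $T_*$, a contradiction.
\end{proof}

\section{Stability estimates}\label{sec:stab}

Let $U_0$ and $\tilde U_0$ be two data obeying the bounds of \S\ref{sec:init}. Put
\[
\ee=\|\delta U_0\|_0^{r_1}+\|\delta k_0'\|_0+\sup_y\int_y^{y+1}|\delta U_0'| .
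\]

\begin{lemma}\label{lem:diff}
At each point $(a,b)\in D\cap\tilde D$,
\begin{equation}\label{eq:diff0}
|\delta t|+|\delta u|+|\delta V|\les\|\delta U_0\|_0,\qquad |\delta\UU^\pm|\les\ee .
\end{equation}
At each point $(x,t)$ with $t\le\min\{T,\tilde T\}$,
\begin{equation}\label{eq:diffJ}
|\delta F^\pm|+|\delta G^\pm|\les\ee,\qquad \delta J^\pm=G^\pm\,\delta P_0^\pm(x)+\OO(\ee).
\end{equation}
The norms of $\delta U_0$ need only be taken within a bounded distance of the label in question.
\end{lemma}

\begin{proof}
Work in the past triangle of the given point. It has bounded size and lies in $D\cap\tilde D$. Normalize $\zeta_0=\tilde\zeta_0=0$ at one of its vertices on the diagonal. On bounded intervals we then have
\[
|\delta\zeta_0|+|\delta H|\les\|\delta U_0\|_0,\qquad |\delta g|\les\ee ,
\]
because $g\circ\zeta_0=k_0'/(2\gamma\zeta_0')$. All first derivatives of $t,\zeta,u,\vp,h$ in $(a,b)$ are bounded, by Lemma~\ref{lem:trans}. From \eqref{eq:first},
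\[
\p_b(\delta u+\tilde h\,\delta\vp)=\tilde h_b\,\delta\vp-\vp_b\,\delta h,\qquad
\p_b(\delta t-\tilde\vp^{-\kappa}\delta\zeta)=\OO(|\delta\vp|+|\delta\zeta|),
\]
and $|\delta h|\les|\delta\zeta|+\|\delta U_0\|_0$. Similar relations hold for $\p_a(\delta u-\tilde h\,\delta\vp)$ and $\p_a(\delta t+\tilde\vp^{-\kappa}\delta\zeta)$. These four combinations control $\delta(t,\zeta,u,\vp)$. Gronwall's inequality in the variable $b-a$ gives $|\delta(t,\zeta,u,\vp)|\les\|\delta U_0\|_0$, and hence the first bound in \eqref{eq:diff0}.

It follows that $|\delta A|+|\delta B|\les\ee$. Since $Y^-=\UU^-Y_0^-(b)$, we have $|\delta N^+|\les\ee+|\delta\UU^-|+|\delta U_0'(b)|$. Therefore
\[
|\delta\UU^+(a,b)|\les\ee+\int_a^b|\delta\UU^-(a,b')|\,db' ,
\]
and symmetrically for $\delta\UU^-$. Gronwall's inequality gives the second bound.

Now fix $a$ and a time $t_1<\min\{T,\tilde T\}$. Define $b$ and $\tilde b$ by $t(a,b)=t_1=\tilde t(a,\tilde b)$, and suppose for instance that $b\le\tilde b$. Then $(a,b)\in D\cap\tilde D$, so
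\begin{equation}\label{eq:shift}
|\tilde t(a,b)-\tilde t(a,\tilde b)|=|\delta t(a,b)|\les\|\delta U_0\|_0 .
\end{equation}
Since $\tilde F^+$ and $\tilde G^+$ are Lipschitz in time, the first bound in \eqref{eq:diffJ} follows. The other family is symmetric. The formula for $\delta J^\pm$ follows from \eqref{eq:JFG}.
\end{proof}

If $\Omega=\RR$, comparison with the constant solution shows that $J^\pm(x,t)$ tends to a positive constant as $|x|\to\infty$, uniformly for $t\le T$. So on either domain the vanishing infimum in Proposition~\ref{prop:crit} is attained.

Call a datum \emph{fast} if $T_*<\infty$ and $J^-$ has a positive lower bound for $t<T_*$.

\begin{corollary}\label{cor:T}
We have $|\delta T|\les\ee+\|\delta U_0\|_1$. The set $\BB^r$ is open, and $T_*$ is continuous on it. The fast data form an open set, on which the lower bound for $J^-$ is locally uniform.
\end{corollary}

\begin{proof}
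Suppose $T<\tilde T$. Then $T=T_*<T_0$, so $J^\pm(x,T)=0$ for some $x$ and some sign. By \eqref{eq:mono} and \eqref{eq:diffJ},
\[
c_0\min\{1,\tilde T-T\}\le\tilde J^\pm(x,T)\les\ee+\|\delta U_0\|_1 .
\]
This proves the estimate. Taking $T_0>T_*$ gives the claims about $\BB^r$. The last claim follows from \eqref{eq:diffJ} and the Lipschitz continuity of $J^-$ in time.
\end{proof}

\section{H\"older estimates}\label{sec:holder}

\begin{lemma}\label{lem:holder}
The functions $Y^\pm$ are bounded in $\CC^r(D)$. Hence so are the first derivatives of $t,\zeta,u,V$. For $1\le j\le n$, the derivatives of order at most $j$ of $\delta(t,u,V)$ are $\OO(\|\delta U_0\|_j)$ on $D\cap\tilde D$.
\end{lemma}

\begin{proof}
Since $D$ contains past triangles, any two of its points are joined in $D$ by at most three segments, each parallel to an axis or on the diagonal, of total length comparable to their distance. It is enough to prove H\"older bounds along such segments.

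Suppose that $Y^\pm$ are bounded in $C^j$ for some $0\le j\le n$. This is true for $j=0$. Put $\mu=\min\{1,r-j\}$. Then $\zeta$ and $\vp$ have bounded continuous derivatives of orders $1$ to $j+1$, so $A$ and $B$ are bounded in $\CC^{j+\mu}$. By \eqref{eq:Y}, $\p_bY^+$ and $\p_aY^-$ are bounded in $C^j$. So it remains to study $Z=\p_a^jY^+$ as a function of $a$, and symmetrically $\p_b^jY^-$ as a function of $b$.

Differentiate $Y^+=Y_0^+(a)+\int_a^bN^+Y^+db'$ a total of $j$ times in $a$. This gives
\begin{equation}\label{eq:Z}
Z(a,b)=Z_0(a)+\int_a^b(N^+Z+Q)(a,b')\,db',\qquad Q=\sum_{i<j}\tbinom ji\,\p_a^{j-i}N^+\,\p_a^iY^+ .
\end{equation}
Here $Z_0$ is the sum of $(Y_0^+)^{(j)}$ and of derivatives of order $j-1$ of $N^+Y^+$, evaluated on the diagonal. The matrix $N^+$ involves only $A$, $B$ and $Y^-$, and $\p_aY^-$ is bounded in $C^j$. Hence $Z_0$, $N^+$ and $Q$ are $\mu$-H\"older in $a$, and they are $C^1$ in $a$ if $j<n$. By Gronwall's inequality and the differentiability of solutions of linear ODEs in a parameter, the same holds for $Z$. Induction on $j$ proves the first assertion.

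For the differences we have $r>1$, so $\ee\les\|\delta U_0\|_1$. We claim that, for $1\le j\le n$, the derivatives of $\delta Y^\pm$ of order at most $j-1$ are $\OO(\|\delta U_0\|_j)$. By \eqref{eq:first} and $\nabla h=hg\nabla\zeta$, this implies the second assertion. The case $j=1$ follows from \eqref{eq:diff0}.

Assume the claim for some $j<n$. Since $g,\tilde g\in C^{j+1}$, the derivatives of order at most $j$ of $\delta A$ and $\delta B$ are $\OO(\|\delta U_0\|_{j+1})$. By \eqref{eq:Y}, the same bound holds for the derivatives of order at most $j-1$ of $\p_b\delta Y^+$ and $\p_a\delta Y^-$. It therefore holds for $\delta Z_0$, $\delta N^+$ and $\delta Q$. By \eqref{eq:Z} and Gronwall's inequality it holds for $\delta Z$, and by symmetry for $\p_b^j\delta Y^-$. This is the claim for $j+1$.
\end{proof}

\section{Estimates along the 3-characteristic}\label{sec:3char}

We now work in a small neighborhood of a fixed fast datum, on which constants may also depend, and we take $T_0$ larger than all the blowup times. We drop the superscript from $\UU^+$, $F^+$, $G^+$ and $P_0^+$.

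Since $t_b=\vp^{-\kappa/2}J^-\sim1$, we can use $(a,t)$ as coordinates. By Lemma~\ref{lem:holder}, $u$ and $V$ are bounded in $\CC^{1+r}(\RR\times[0,T_*])$ in these coordinates. On the common strip of two solutions,
\begin{equation}\label{eq:dV}
\|\delta u\|_j+\|\delta V\|_j\les\|\delta U_0\|_j,\qquad 0\le j\le n .
\end{equation}
Indeed, the $(a,t)$ derivatives of order at most $j$ of $(u,V)$ are smooth functions of the $(a,b)$ derivatives of order at most $j$ of $(t,u,V)$. The latter are Lipschitz. Moreover $|b-\tilde b|\les\|\delta U_0\|_0$ by \eqref{eq:shift}. So \eqref{eq:dV} follows from \eqref{eq:diff0} and Lemma~\ref{lem:holder}.

By \eqref{eq:Yt}, $\p_t\UU=\NN(V,V_t)\,\UU$, and the coefficient is bounded in $\CC^r$. Hence $\UU(\cdot,t)$ is bounded in $\CC^r$, and
\begin{equation}\label{eq:timeLip}
\|\UU(\cdot,t)-\UU(\cdot,t')\|_r\les|t-t'| .
\end{equation}
The next proposition improves on this regularity.

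\begin{proposition}[\bf Smoothing]\label{prop:smooth}
Let $\theta_0=r(1-r)$ if $r<1$, and $\theta_0=\lfloor r\rfloor+1-r$ if $r\ge1$. Uniformly in $t$,
\[
\|\UU(\cdot,t)\|_{r+\theta_0}\les1,\qquad \|\delta\UU(\cdot,t)\|_j\les\|\delta U_0\|_j\quad(1\le j\le n).
\]
\end{proposition}

\begin{proof}
We regard $\UU$ as a functional of $V$. Let $V$ and $\tilde V$ be any two functions on a strip that are bounded in $\CC^{1+r}$ and take values in a fixed compact subset of $(0,\infty)^2$.

\emph{The case $r\ge1$.} We claim that
\begin{equation}\label{eq:claim}
\|\delta\UU(\cdot,t)\|_j\les\|\delta V\|_j\qquad\text{for integers }1\le j\le r .
\end{equation}
By extension and mollification we may assume that $V$ and $\tilde V$ are smooth. Clearly $|\delta\UU|\les\|\delta V\|_1$. Differentiating the equation and using Duhamel's formula, we get
\[
\p_a^j\UU(a,t)=\UU(a,t)\int_0^t\bigl(\Lambda\,\p_t\p_a^jV+Q_j\bigr)\,dt' .
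\]
Here $\Lambda$ is the linear map $v\mapsto\UU^{-1}(\p_{\dot V}\NN\cdot v)\,\UU$. The term $Q_j$ is a smooth function of the derivatives of $V$ of order at most $j$ and of $\p_a^i\UU$ for $i<j$. By induction on $j$, $|\delta Q_j|\les\|\delta V\|_j$. The difference of the leading integrals is
\[
\int_0^t\delta\Lambda\,\p_t\p_a^j\tilde V\,dt'+\int_0^t\Lambda\,\p_t\p_a^j\delta V\,dt' .
\]
The first integral is $\OO(\|\delta V\|_1)$, since $j+1\le1+r$. In the second, $\Lambda$ is Lipschitz in time because $V_{tt}$ is bounded. An integration by parts bounds it by $C\|\delta V\|_j$. This proves \eqref{eq:claim}.

Together with \eqref{eq:dV}, this gives the second estimate of the proposition. For the first, take $\tilde V=V(\cdot+d,\cdot)$ and $j=\lfloor r\rfloor$. Then $\|\delta V\|_j\les|d|$, so $\UU(\cdot,t)$ is bounded in $\CC^{j+1}$.

\emph{The case $r<1$.} Take the same translate, with $0<d\le1$. Then $|\delta V|\les d$ and $|\p_t\delta V|\les d^r$. The mean value theorem gives
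\[
\delta\UU=\UU\int_0^t\UU^{-1}\,\delta\NN\,\tilde\UU\,dt'=\UU\int_0^t(\Lambda_0\,\delta V+\Lambda_1\,\p_t\delta V)\,dt' ,
\]
where $\Lambda_0$ is bounded and $\Lambda_1$ is bounded in $\CC^r$ as a function of time. We estimate the last term as in Young's integral \cite{Young}. Mollify $\Lambda_1$ at a scale $\varrho\le1$. The error is $\OO(\varrho^r)$, and the mollified function has derivative $\OO(\varrho^{r-1})$. Integrating by parts in the mollified part,
\[
|\delta\UU|\les\varrho^rd^r+\varrho^{r-1}d .
\]
The choice $\varrho=d^{1-r}$ gives $|\delta\UU|\les d^{\,r+r(1-r)}$.
\end{proof}

Interpolation with \eqref{eq:diffJ} gives, at equal times,
\begin{equation}\label{eq:interp}
\|\delta F(\cdot,t)\|_s+\|\delta G(\cdot,t)\|_s\les\ee^{\,1-s/(r+\theta_0)},\qquad 0\le s\le r .
\end{equation}

For a fast datum, define
\begin{equation}\label{eq:f}
f=J^+(\cdot,T_*)=F_*J_0+G_*P_0,\qquad F_*=F(\cdot,T_*),\quad G_*=G(\cdot,T_*).
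\end{equation}
Then $f\ge0$ and $f$ has a zero. Proposition~\ref{prop:smooth}, Corollary~\ref{cor:T}, \eqref{eq:timeLip} and \eqref{eq:interp} show that, for some $\theta>0$,
\begin{gather}
|\delta T_*|+\|\delta f\|_r\les\|\delta U_0\|_{1+r}^\theta,\label{eq:fcont}\\
\|\delta F_*\|_j+\|\delta G_*\|_j\les\|\delta U_0\|_j,\qquad \|\delta f\|_j\les\|\delta U_0\|_{j+1}\qquad(1\le j\le n).\label{eq:fLip}
\end{gather}

\begin{proposition}[\bf Cusp criterion]\label{prop:cusp}
Let $s>0$ and $\nu=\frac1{1+s}$. A datum in $X^r$ forms a $C^\nu$ cusp in $w$ if and only if it is fast, $f$ has exactly one zero $a_*\in\Omega$, and $f(a)\sim|a-a_*|^s$ near $a_*$. In this case $a_*$ is the label, and $z(\cdot,t)$ and $k(\cdot,t)$ are bounded in $\CC^{1+\min\{r,\nu\}}$ for $t\le T_*$.
\end{proposition}

\begin{proof}
By \eqref{eq:ky}, $\p_yk$ is always bounded. By \eqref{eq:dict} and \eqref{eq:trans}, $\p_yz$ is bounded exactly when $J^-$ is bounded below. So we may assume that the datum is fast. Let $W=w\circ\eta$. By \eqref{eq:dict},
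\begin{equation}\label{eq:Wa}
\eta_a\sim J^+,\qquad W_a=2h^{1/2}P^++\tfrac1{2\gamma}(\sigma\p_yk)\circ\eta\;\eta_a .
\end{equation}
Hence $-W_a\sim1$ wherever $J^+$ is small enough.

If $f$ has a single zero, then $(a,t)\mapsto(\eta,t)$ is a homeomorphism of $\Omega\times[0,T_*]$. Its Jacobian vanishes only at $(a_*,T_*)$. This gives (a) of Definition~\ref{def:cusp}.

Conversely, assume (a). Along the characteristic issuing from a zero of $f$ we have $\p_yw\to-\infty$, so that characteristic ends at $y_*$. The labels that end at $y_*$ form an interval. If this interval were not a point, then $f$ would vanish on it and $W(\cdot,T_*)$ would be strictly decreasing on it. This contradicts the continuity of $w$. So $f$ has a single zero $a_*$.

Near $a_*$, at time $T_*$, we have $-\p_yw\sim1/\eta_a$. Thus (c) says that $\eta_a\sim|\eta-y_*|^{1-\nu}$. By integration, this is equivalent to $\eta_a\sim|a-a_*|^s$.

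Finally, $\eta_a(a,t)\gtrsim\min\{c_0,f(a)\}$ by \eqref{eq:mono}. So at each fixed time $a$ is locally $\nu$-H\"older in $y$, uniformly. The functions $b$ and $\zeta$ are uniformly Lipschitz in $y$. Moreover $V$ is Lipschitz in $(a,b)$, and $Y^-$ is Lipschitz in $a$ and $r_1$-H\"older in $b$. The last assertion now follows from \eqref{eq:ky} and \eqref{eq:dict}.
\end{proof}

\section{Proving the theorems}\label{sec:proof}

All the perturbations that we construct change only $w_0$. For such a perturbation, \eqref{eq:Y0} gives
\begin{equation}\label{eq:dP}
\delta P_0^+=\frac{\delta w_0'-\frac1{4\gamma}k_0'\,\delta w_0}{2h_0^{1/2}},\qquad \delta P_0^-=\frac{k_0'\,\delta w_0}{8\gamma h_0^{1/2}},\qquad \|\delta J_0\|_j\les\|\delta w_0\|_j\quad(0\le j\le n+1).
\end{equation}
Fix $\psi_i\in C_c^\infty(-1,1)$, for $i\ge1$, with $\psi_i'(x)=x^i/i!$ near $0$.

\subsection{Proof of Theorem~\ref{thm:codim}}

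By Proposition~\ref{prop:cusp}, $\bar U_0$ is fast and $\bar f(a)\sim\min\{1,|a-a_*|\}^r$, where $|a-a_*|$ is the distance in $\Omega$. In particular $\bar f^{(j)}(a_*)=0$ for $0\le j\le n$. We choose $\VV$ to consist of fast data.

\emph{Step 1: equations for $\MM$.} We claim that
\begin{equation}\label{eq:M}
\MM=\{U_0\in\VV:\ f^{(j)}(a_*)=0\text{ for }1\le j\le n\}.
\end{equation}
If $U_0\in\MM$, then $f=\OO(|a-a_*|^r)$, so these derivatives vanish. Conversely, suppose they vanish, and let $\eps=\|U_0-\bar U_0\|_{1+r}$. Taylor's theorem and \eqref{eq:fcont} give
\begin{equation}\label{eq:ratio}
f(a)-f(a_*)=\bigl(1+\OO(\eps^\theta)\bigr)\bar f(a)\qquad\text{for all }a\in\Omega .
\end{equation}
So $a_*$ is the only minimum point of $f$. Since $\min f=0$, we have $f(a_*)=0$. Proposition~\ref{prop:cusp} now gives $U_0\in\MM$.

\emph{Step 2: the profile.} Let $U_0\in\MM$, and evaluate each solution at its own blowup time. By \eqref{eq:dV} and \eqref{eq:fcont}, the differences of $u$, $V$ and $\eta$ are $\OO(\eps^\theta)$. By interpolation so is the difference of $W_a$, after decreasing $\theta$. By \eqref{eq:dict}, \eqref{eq:Wa} and \eqref{eq:ratio},
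\[
\eta_a=(1+\OO(\eps^\theta))\bar\eta_a,\qquad W_a=(1+\OO(\eps^\theta))\bar W_a
\]
on a fixed neighborhood of $a_*$. Put $\Delta(s)=\bar w(\bar y_*+s,\bar T_*)-\bar w(\bar y_*,\bar T_*)$. Integrating from $a_*$, we see that the left side of \eqref{eq:profile} equals $(1+\OO(\eps^\theta))\,\Delta\bigl((1+\OO(\eps^\theta))s\bigr)$. Since $|s\Delta'(s)|\sim|\Delta(s)|$, this proves \eqref{eq:profile}. The rest of (ii) is contained in \eqref{eq:fcont} and Proposition~\ref{prop:cusp}.

\emph{Step 3: transversality.} Let $n\ge1$. For $\xi\in\RR^n$, with the maximum norm, and $0<\ell\le1$, put
\[
v_\xi=\Bigl(\ell\sum_{i=1}^n\xi_i\,\psi_i\bigl(\tfrac{y-a_*}\ell\bigr),\,0,\,0\Bigr),\qquad \omega=\frac{\bar G_*(a_*)}{2\bar h_0(a_*)^{1/2}} .
\]
By \eqref{eq:trans}, $\omega>0$. We claim that $\ell$, then $\VV$ and an open interval $I\ni a_*$, can be chosen so that the following holds. Whenever $U_0$ and $\tilde U_0=U_0+v_\xi$ lie in $\VV$,
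\begin{equation}\label{eq:transv}
|\ell^j\,\delta f^{(j)}(a)-\omega\xi_j|\le\tfrac\omega4|\xi|\qquad\text{for }a\in I,\ 1\le j\le n .
\end{equation}
To see this, write
\begin{equation}\label{eq:split}
\delta f=\delta F_*\,J_0+\delta G_*\,P_0+\tilde F_*\,\delta J_0+\tilde G_*\,\delta P_0 .
\end{equation}
We have $\|v_\xi\|_j\les\ell^{1-j}|\xi|$. By \eqref{eq:fLip} and \eqref{eq:dP}, every term of $\ell^j\delta f^{(j)}$ is $\OO(\ell|\xi|)$, except the one in which all $j$ derivatives fall on $\delta w_0'$. That term is
\[
\frac{\tilde G_*(a)}{2h_0(a)^{1/2}}\sum_i\xi_i\,\psi_i^{(j+1)}\bigl(\tfrac{a-a_*}\ell\bigr).
\]
Since $\psi_i^{(j+1)}(0)$ is $1$ for $i=j$ and $0$ otherwise, \eqref{eq:transv} follows.

The vectors $v_\xi$ span a complement of the closed subspace
\[
X_0=\{(v_1,v_2,v_3):\ v_1^{(j+1)}(a_*)=0\text{ for }1\le j\le n\}.
\]
The map $\Xi(U_0)=(\ell^jf^{(j)}(a_*))_{j=1}^n$ is Lipschitz by \eqref{eq:fLip}, and it vanishes at $\bar U_0$. By \eqref{eq:transv}, for small $v\in X_0$ the map
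\[
\xi\mapsto\xi-\omega^{-1}\,\Xi(\bar U_0+v+v_\xi)
\]
is a contraction of a small ball. Its fixed point is a Lipschitz function of $v$. Taking $\VV$ to be a product neighborhood, \eqref{eq:M} shows that $\MM$ is the graph of this function. This proves (i).

\emph{Step 4: the label.} Suppose $q_0^w$ is of class $\CC^{r'}$ near the label $a_1$, with $r'>r$. By \eqref{eq:f} and Proposition~\ref{prop:smooth}, $f$ is of class $\CC^{r''}$ near $a_1$ for some $r''>r$. So $f$ equals a polynomial of degree at most $r$, up to an error $o(|a-a_1|^r)$. This is compatible with $f\sim|a-a_1|^r$ only if $r$ is an even integer. This proves (iii).

\emph{Step 5: even $r$.} Under the hypothesis of (iv), $n=r-1$. By Proposition~\ref{prop:smooth}, $\bar f$ has $r$ continuous derivatives near $a_*$, and $\bar f^{(r)}(a_*)>0$. Shrink $I$ and then $\VV$. By \eqref{eq:fcont}, every datum in $\VV$ then has $f^{(r)}\sim1$ almost everywhere on $I$, and $f>0$ outside $I$. The function $f^{(r-1)}$ has a unique zero $a_1\in I$. It depends in a Lipschitz way on $U_0$, by \eqref{eq:fLip}.

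By Taylor's theorem at $a_1$ and Proposition~\ref{prop:cusp}, the datum forms a $C^\nu$ cusp if and only if $f^{(j)}(a_1)=0$ for $1\le j\le r-2$. Now repeat Step 3 with $\xi\in\RR^{r-2}$ and $\Xi(U_0)=(\ell^jf^{(j)}(a_1))_{j=1}^{r-2}$. The only new term in $\delta\Xi$ is $\ell^j(f^{(j)}(\tilde a_1)-f^{(j)}(a_1))$. It is bounded by $C_\ell|\xi|$ times the supremum of $|f^{(j+1)}|$ between $a_1$ and $\tilde a_1$. This supremum tends to zero as $\VV$ shrinks, because $\bar f^{(j+1)}(a_*)=0$. So the contraction argument applies, and (iv) follows. \qed

\begin{remark}\label{rem:theta}
Suppose that $r\le1$ and that $\bar z_0,\bar k_0$ are constant, as in \cite{NRSV}. Then one may take $\theta=1$. Indeed $\|g\|_r\les\eps$, so \eqref{eq:Y} gives $P^+=P_0^++\OO(\eps)$ and $P^-=\OO(\eps)$. In the coordinates $(a,t)$ we have $\p_a\vp=h^{-1/2}(P^+-J^+P^-/J^-)$, while $\p_t\vp$ and $\nabla h$ are $\OO(\eps)$. Hence $\|V-\bar V\|_1\les\eps$. Also $\p_th=H'(\zeta)\vp^\kappa$ is $\OO(\eps)$ in $\CC^r$. Thus $\NN$ and $\UU$ change by $\OO(\eps)$ in $\CC^r$. The proof of Corollary~\ref{cor:T} then gives $|T_*-\bar T_*|\les\eps$, so \eqref{eq:fcont} holds with $\theta=1$. By \eqref{eq:Wa}, so does Step 2.
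\end{remark}

\subsection{Proof of Theorem~\ref{thm:generic}}

\emph{Step 1: openness.} The set $\BB^r$ is open by Corollary~\ref{cor:T}. For $r\le1$, the set of cusp data is open by Theorem~\ref{thm:codim}(i). For $r>2$, the criterion of Proposition~\ref{prop:cusp} with $s=2$ says that $f\in C^2$ has a single zero, at which $f''>0$. This condition is open by \eqref{eq:fcont}.

\emph{Step 2: blowup is dense on the line.} Approximate a given datum by one that equals $U_\infty$ for $y\ge L$. Add to $w_0$ a small nonzero smooth bump supported in $(L,\infty)$. To the right of the 3-characteristic from $L$, the solution depends only on the data in $[L,\infty)$. So it is a simple wave there, and \eqref{eq:simple} forces $T_*<\infty$.

\emph{Step 3: separating the two families.} Let $U_0\in\BB^r$. By reflection we may assume that $J^+(a_*,T_*)=0$ for some $a_*$. Nothing is assumed about $J^-$ or about other zeros of $J^+$.

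Choose an odd function $\psi\in\CC^{1+r}$, supported in $[-3,3]$, such that
\[
\psi'(x)=-1+|x|^{r_2}\quad\text{for }|x|\le1,\qquad \psi'(x)\ge0\quad\text{for }|x|\ge1 .
\]
Fix a small $\eps>0$. For $|\tau|\le1$ and small $\ell>0$, define $\tilde U_0$ by
\begin{equation}\label{eq:bump}
\delta w_0(y)=\eps\,\ell^{1+r}(\psi+\tau\psi_1)\bigl(\tfrac{y-a_*}\ell\bigr),\qquad \delta z_0=\delta k_0=0 .
\end{equation}
Then $\|\delta U_0\|_{1+r}\les\eps$. We let $\ell\to0$ with $\eps$ fixed; all estimates below are uniform in $\tau$. Since $(1+r)r_1>r$, we have
\[
\ee=o(\ell^r),\qquad |\delta T_*|\les\ell^r .
\]
By \eqref{eq:dP}, $-\delta P_0^+(a_*)\sim\eps\ell^r$ and $\delta P_0^-=o(\ell^r)$. Also $\delta P_0^+(a)=0$ for $|a-a_*|\ge3\ell$.

Put $t_1=\min\{T_*,\tilde T_*\}$. By \eqref{eq:diffJ} and \eqref{eq:trans},
\[
0\le\tilde J^+(a_*,t_1)\le C(T_*-t_1)-c\,\eps\ell^r+o(\ell^r).
\]
Hence $t_1=\tilde T_*$ and $T_*-\tilde T_*\gtrsim\eps\ell^r$. By \eqref{eq:mono}, the unperturbed Jacobians satisfy $J^\pm\gtrsim\eps\ell^r$ for $t\le\tilde T_*$. Using \eqref{eq:diffJ} again, we conclude for small $\ell$ that
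\begin{equation}\label{eq:sep}
\tilde U_0\text{ is fast},\qquad \tilde f(a)>0\quad\text{for }|a-a_*|\ge3\ell .
\end{equation}
In particular, fast data and their reflections are dense in $\BB^r$.

\emph{Step 4: creating the cusp.} By Step 3 we may now assume that $U_0$ itself is fast, with $f(a_*)=0$. Apply the perturbation \eqref{eq:bump} again, with $\eps$ so small that the estimates of \S\ref{sec:3char} hold. For a function $v$ write
\[
v_\ell(x)=\ell^{-r}v(a_*+\ell x),\qquad |x|\le3 .
\]
Let $\omega=G_*(a_*)/(2h_0(a_*)^{1/2})>0$. We claim that
\begin{equation}\label{eq:zoom}
(\tilde f-f)_\ell=\text{constant}+\eps\omega\,(\psi+\tau\psi_1)'+o(1)\qquad\text{in }\CC^r([-3,3]).
\end{equation}

The function $J^+(\cdot,\tilde T_*)-f$ is $\OO(\ell^r)$ in $\CC^r$, by \eqref{eq:timeLip}. After rescaling it is a constant plus $\OO(\ell^{r_1})$. It remains to consider $\delta J^+(\cdot,\tilde T_*)$. We split it into four terms as in \eqref{eq:split}, with both transfer matrices evaluated at time $\tilde T_*$.

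By \eqref{eq:interp} and $\ee=o(\ell^r)$,
\[
\|\delta F\|_s+\|\delta G\|_s=o(\ell^{r-s})\qquad\text{for }0\le s\le r .
\]
So the first two terms are $o(1)$ in $\CC^r$ after rescaling. Next, $(\delta w_0)_\ell=\OO(\ell)$ in $\CC^r$. This disposes of $\tilde F\,\delta J_0$ and of the part of $\tilde G\,\delta P_0$ that contains $k_0'$. Finally, $(\delta w_0')_\ell=\eps(\psi+\tau\psi_1)'$, and its coefficient $\tilde G/(2h_0^{1/2})$, evaluated at $a_*+\ell x$, tends to $\omega$ in $\CC^r([-3,3])$. This proves \eqref{eq:zoom}.

If $r\le1$, take $\tau=0$. If $r>1$, then $f'(a_*)=0$ and $\psi''(0)=0$, so \eqref{eq:zoom} gives
\[
\ell^{1-r}\tilde f'(a_*)=\eps\omega\tau+o(1).
\]
The left side is continuous in $\tau$ by \eqref{eq:fcont}. So we can choose $\tau=o(1)$ with $\tilde f'(a_*)=0$.

In both cases, $\mathcal R=(\tilde f-f)_\ell-\eps\omega\psi'$ is a constant plus $o(1)$ in $\CC^r$, and $\mathcal R'(0)=0$ if $r>1$. Thus $|\mathcal R(x)-\mathcal R(0)|\le o(1)|x|^{r_2}$. On the other hand, $\psi'(x)-\psi'(0)\gtrsim|x|^{r_2}$ on $[-3,3]$. Since $f\ge0=f(a_*)$, we obtain for small $\ell$
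\[
\tilde f(a)-\tilde f(a_*)\gtrsim\eps\,\ell^{r-r_2}|a-a_*|^{r_2}\qquad\text{for }|a-a_*|\le3\ell .
\]
Together with \eqref{eq:sep}, this shows that $a_*$ is the only zero of $\tilde f$. The bound $\tilde f\les|a-a_*|^{r_2}$ holds because $\tilde f\in\CC^{r_2}$ has a minimum at $a_*$. By Proposition~\ref{prop:cusp}, $\tilde U_0$ forms a $C^{1/(1+r_2)}$ cusp. Since $\eps$ is arbitrary, these data are dense in $\BB^r$.

\emph{Step 5: empty interior for $1<r<2$.} Suppose that all data near $\bar U_0$ form a $C^{1/(1+r)}$ cusp. By reflection we may assume that $\bar U_0$ is fast. Here $n=1$. For small $\xi\in\RR$, let $f_\xi$ be the function \eqref{eq:f} of the datum $\bar U_0+v_\xi$ from Step 3 of the previous proof. Its unique zero $a(\xi)$ depends continuously on $\xi$, and $f_\xi'(a(\xi))=0$. By \eqref{eq:transv}, with $\ell$ fixed,
\[
f_\xi'(a)-f_{\xi'}'(a)\sim\xi-\xi'\qquad\text{for }a\in I,\ \xi\neq\xi' .
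\]
Hence $\xi\mapsto a(\xi)$ is injective. Its inverse $\xi(a)$ is a monotone function on an interval, so it is differentiable at some interior point $a_1$. For $a$ near $a_1$,
\[
|f_{\xi(a_1)}'(a)|=|f_{\xi(a_1)}'(a)-f_{\xi(a)}'(a)|\les|\xi(a_1)-\xi(a)|\les|a-a_1| .
\]
Therefore $f_{\xi(a_1)}(a)\les|a-a_1|^2$. Since $r<2$, this contradicts $f_{\xi(a_1)}(a)\sim|a-a_1|^r$. \qed

\end{document}
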